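\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cBd}{\mathcal B_{\mathrm d}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

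\begin{document}

\title[Typical Beltrami fields]{Typical Beltrami fields: the Kupka--Smale property and chaos enclosed by invariant tori}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Kupka--Smale theorem for Beltrami fields in Euclidean space. We deduce that a typical Beltrami field has horseshoes inside every vortex tube that admits a global section, and near every elliptic periodic orbit. Here ``typical'' means both generic and almost sure for any Gaussian measure of full support. We also show that every homoclinic tangency of a Beltrami field unfolds nondegenerately, as conjectured by Berger, Florio and Peralta-Salas, and that a generic decaying Beltrami field with an elliptic orbit has universal dynamics. Finally, we show that harmonic and Beltrami fields of toroidal domains with a global section are chaotic for an open and dense set of boundaries.
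\end{abstract}
\maketitle

\section{Introduction}

A Beltrami field is a solution of the equations
\begin{equation}\label{Beltrami}
\curl u=\la u\,,\qquad \Div u=0\,,
\end{equation}
where $\la$ is a constant. It is a steady flow of an ideal fluid with pressure $-\frac12|u|^2$, and in plasma physics it describes a force-free magnetic field. Arnold's structure theorem shows that an analytic steady flow in a bounded domain is integrable unless its velocity and vorticity are everywhere collinear. Arnold expected Beltrami fields, in contrast, to have orbits as complicated as those of celestial mechanics \cite{Ar65,Ar66,He66}. The picture that he had in mind is that of a typical Hamiltonian system with two degrees of freedom. Each elliptic periodic orbit is surrounded by invariant tori, and between these tori lie further elliptic orbits, as well as hyperbolic orbits whose invariant manifolds cross.

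The elements of this picture have been constructed one at a time. Enciso and Peralta-Salas obtained periodic orbits and invariant tori of any knot type \cite{Annals,Acta}. Together with Luque, they then placed hyperbolic orbits inside the tori:

\begin{theorem}[\cite{ELP}]\label{T.ELP}
Fix $\la\neq0$, $\de>0$, an integer $M$ and finitely many disjoint solid tori $\cT_k\subset\RR^3$. There are a diffeomorphism $\Phi$ of $\RR^3$ and a solution of \eqref{Beltrami} in $\RR^3$, with $|u(x)|\leq C/(1+|x|)$, such that each $\Phi(\cT_k)$ is invariant, contains $M$ hyperbolic periodic orbits, and is filled with invariant tori up to a fraction $\de$ of its volume.
\end{theorem}

Whether these orbits can have transverse homoclinic intersections was left open in \cite{ELP}, where two obstacles are pointed out. The splitting of the separatrices should be exponentially small. Moreover, Beltrami fields have infinite codimension among divergence-free fields, so the usual perturbation arguments do not apply to them.

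Chaos was later found by other means. Enciso, Peralta-Salas and Romaniega \cite{EPSR} proved that a Gaussian random Beltrami field almost surely has knotted invariant tori and, somewhere in space, horseshoes. Berger, Florio and Peralta-Salas \cite{BFP} found a nonempty open set of Beltrami fields in which a generic field has universal dynamics, so that Arnold's picture appears in some of its return maps. Both results start from specially designed fields, and neither says what happens inside a given invariant torus or near a given elliptic orbit. Even the density of Kupka--Smale fields was unknown. In \cite[Section 1]{BFP} it is conjectured that every homoclinic tangency of a Beltrami field can be unfolded, and this is singled out as the main difficulty in proving that density.

In this paper we show that Arnold's picture is the rule. Fix $\la\ne0$. Let $\cB$ be the Fr\'echet space of solutions of \eqref{Beltrami} in $\RR^3$, with the topology of locally uniform convergence. Let $\cBd$ be the Banach space of \emph{decaying} solutions, for which $(1+|x|)|u(x)|$ is bounded. We will work with a class of \emph{negligible} subsets of $\cB$ (Definition~\ref{D.negl}). A negligible set is meager in $\cB$, meets $\cBd$ in a meager subset of $\cBd$, and is null for every Gaussian measure of full support, such as that of \cite[Proposition 3.8]{EPSR}.

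A periodic orbit is \emph{elliptic} if its multipliers are not real. It is \emph{generic elliptic} if, in addition, they are not roots of unity and the twist (the first Birkhoff coefficient) is nonzero. We say that a field is \emph{Kupka--Smale} if its zeros are hyperbolic, its periodic orbits are hyperbolic or generic elliptic, and the stable and unstable manifolds of its zeros and hyperbolic periodic orbits meet transversally. A \emph{regular vortex tube} is a smooth compact invariant solid torus with a global section, that is, a meridian disk which is transverse to the field and meets every orbit of the solid torus in forward and backward time. The tubes of \cite{Acta} and of Theorem~\ref{T.ELP} are regular.

\begin{theorem}\label{T.main}
Every $u\in\cB$ outside a negligible set has the following properties:
\begin{enumerate}
\item[(i)] It is Kupka--Smale.
\item[(ii)] Every regular vortex tube contains infinitely many hyperbolic periodic orbits. Each hyperbolic periodic orbit in the tube has transverse homoclinic orbits on all the branches of its invariant manifolds. In particular, the tube contains horseshoes and has positive topological entropy.
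\item[(iii)] Every neighborhood of an elliptic periodic orbit contains a regular vortex tube enclosing this orbit, and infinitely many other elliptic periodic orbits.
\end{enumerate}
\end{theorem}

The structures in Theorem~\ref{T.ELP} persist under small perturbations. Hence, after adding a generic small decaying field, each of the $M$ hyperbolic orbits has transverse homoclinic orbits inside its knotted tube. This answers the question left open in \cite{ELP}.

Our second result holds for all Beltrami fields, typical or not. Its first part is the conjecture of \cite{BFP}.

\begin{theorem}\label{T.tang}
Let $u\in\cB$.
\begin{enumerate}
\item[(i)] Every homoclinic or heteroclinic tangency between hyperbolic periodic orbits of $u$ is unfolded nondegenerately by a family $u+\ep v$ with $v\in\cBd$. In fact, any finite jet of the splitting function can be varied freely by decaying perturbations.
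\item[(ii)] Let $U$ be a neighborhood of an elliptic periodic orbit of $u$. There are arbitrarily small $v\in\cBd$ such that $u+v$ has an orbit of quadratic homoclinic tangency in $U$.
\end{enumerate}
\end{theorem}

In \cite{BFP}, a field is called \emph{universal} if its return maps to transverse disks, in suitable coordinates, are $C^\infty$-dense among the area- and orientation-preserving embeddings of the disk into the plane. The Newhouse domain is defined there as the interior of the closure of the set of decaying fields having a homoclinic tangency that unfolds nondegenerately among decaying fields. By \cite[Theorem B]{BFP}, a generic field in this domain is universal. Having an elliptic orbit is an open condition, so Theorem~\ref{T.tang} gives:

\begin{corollary}
Every decaying Beltrami field with an elliptic periodic orbit belongs to the Newhouse domain. Therefore, a generic decaying Beltrami field with an elliptic periodic orbit is universal.
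\end{corollary}

Arnold's original setting was a bounded domain, where the field cannot be chosen freely. Let $\Om\subset\RR^3$ be a \emph{toroidal domain}, meaning that $\overline\Om$ is a smooth solid torus, and let $\la$ be any real number. Unless $\la$ lies in a discrete set of nonzero eigenvalues \cite{YG}, there is a unique solution $u_\Om$ of \eqref{Beltrami} that is tangent to $\pd\Om$ and has unit flux through a meridian disk. For $\la=0$ it is the harmonic, or vacuum, field of $\Om$. Let $\cD_\la$ be the set of toroidal domains for which $\la$ is not an eigenvalue and $\overline\Om$ is a regular vortex tube of $u_\Om$. This set is open in the $C^\infty$ topology. It contains the sufficiently thin tubes around any closed curve with positive curvature \cite[Section 2]{ELP}.

\begin{theorem}\label{T.domain}
Let $\la\in\RR$. For a residual set of domains $\Om\in\cD_\la$, the field $u_\Om$ has properties (i)--(iii) of Theorem~\ref{T.main} in $\Om$. It has infinitely many hyperbolic periodic orbits, and all but finitely many of them have transverse homoclinic orbits. In particular, $u_\Om$ has a horseshoe for all $\Om$ in an open and dense subset of $\cD_\la$.
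\end{theorem}

A transverse homoclinic orbit prevents $\Om$ from being filled with nested invariant tori. Following the recent counterexamples to Grad's conjecture \cite{GLT}, nonsymmetric vacuum and force-free fields with nested tori have been found \cite{Lopez,SBKB}. By Theorem~\ref{T.domain}, the domains with this property are nowhere dense in $\cD_\la$.

Let us describe the strategy of the proofs. For general conservative systems, the Kupka--Smale theorem \cite{Robinson} and the genericity of homoclinic orbits and tangencies near elliptic points \cite{Zehnder,MR,GT} rest on localized perturbations. For analytic systems one approximates such perturbations \cite{BT}. This is not possible for Beltrami fields, and we argue by duality instead. If the jet of a Poincar\'e map or of a splitting function could not be varied freely, there would be a distribution, supported on a few orbits, that annihilates all Beltrami fields. The field generated by this source then vanishes off the orbits, as in the classical proof of Runge-type theorems \cite{Browder}. This forces the leading symbol of the source to vanish on complex isotropic directions.

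At each point of an orbit, this shows that we can perturb by Hamiltonians that are harmonic on the normal plane. These are very few. However, the linearized flow deforms the conformal structure of the normal plane, and the harmonic polynomials of the different conformal structures span all polynomials. A similar use of the linearized flow was made for geodesic flows in \cite{KT}. Once the Kupka--Smale property is known, homoclinic orbits come from the topological theory of Mather, Pixton and Oliveira \cite{Mather,Pixton,Oliveira}, in the form given in \cite{OC}. Tangencies come from a winding number argument. No splitting is ever estimated.

Two limitations should be mentioned. We do not treat the interior of vortex tubes without a global section, beyond (i) and (iii). We also make no claim about the volume of the set of chaotic orbits.

The paper is organized as follows. Section~\ref{S.sources} contains the results on sources and on negligible sets. In Section~\ref{S.jets} we apply them to Poincar\'e maps and invariant manifolds. Theorem~\ref{T.main} is proved in Section~\ref{S.proof}, the proof of Theorem~\ref{T.tang} is completed in Section~\ref{S.tang}, and toroidal domains are studied in Section~\ref{S.domains}.

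\section{Nonradiating sources and negligible sets}\label{S.sources}

In Subsection~\ref{SS.nonrad} we show that a source supported on curves that annihilates all Beltrami fields generates no field. In Subsection~\ref{SS.symbol} we derive an algebraic consequence of this. Subsection~\ref{SS.negl} contains the transversality lemma that we will use. Unless $\cB$ is involved, $\la$ can be any real number. The dot product is extended bilinearly to $\CC^3$.

\subsection{Nonradiating sources}\label{SS.nonrad}

We call a compact subset of $\RR^3$ \emph{thin} if its two-dimensional Hausdorff measure is zero. This holds if it is contained in a countable union of smooth arcs. The complement of a thin set is connected.

A compactly supported vector-valued distribution $J$ is \emph{nonradiating} if there is a distribution $W$ such that
\begin{equation}\label{nonrad}
(\curl-\la)W=\curl J\,,\qquad \Div W=0\,,\qquad \supp W\subset\supp J\,.
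\end{equation}
The function $G(x):=\cos(\la|x|)/(4\pi|x|)$ satisfies $-(\Delta+\la^2)G=\de_0$. Since $\curl^2=-\Delta$ on divergence-free fields, the distribution
\begin{equation}\label{W0}
W_0:=\curl(\curl+\la)(G*J)
\end{equation}
always satisfies the first two conditions in \eqref{nonrad}. It is analytic outside $\supp J$.

We will use the approximation theorem \cite[Theorem 8.3]{Acta} only for balls. It states that, if $\la\ne0$, a Beltrami field defined near a closed ball can be approximated on that ball, in any $C^k$ norm, by fields in $\cBd$. In particular, $\cBd$ is dense in $\cB$.

\begin{lemma}\label{L.runge}
If $J$ has thin support and $\langle J,v\rangle=0$ for all $v\in\cB$, then $J$ is nonradiating.
\end{lemma}

\begin{proof}
Take a closed ball containing $\supp J$ in its interior, a point $x'$ outside the ball and $c\in\RR^3$. Since $\curl$ is formally self-adjoint,
\[
c\cdot W_0(x')=\langle J,v\rangle\,,\qquad v:=\curl(\curl+\la)\big(G(\cdot-x')\,c\big)\,.
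\]
The field $v$ solves \eqref{Beltrami} away from $x'$, so $\langle J,v\rangle=0$ by the approximation theorem. Thus $W_0$ vanishes outside the ball. By analyticity it vanishes on the connected set $\RR^3\backslash\supp J$.
\end{proof}

\subsection{The symbol of a nonradiating source}\label{SS.symbol}

Let $\ga(t)$ be a smooth embedded arc with an orthonormal normal frame $e_1(t),e_2(t)$. We use the coordinates $x=\ga(t)+y_1e_1(t)+y_2e_2(t)$, and we identify $y\in\RR^2$ and $\xi\in\CC^2$ with normal vectors. A distribution $V$ supported on the arc is locally of the form
\[
\langle V,v\rangle=\sum_{|\beta|\leq m}\big\langle V_\beta,\pd_y^\beta v(\cdot,0)\big\rangle\,,
\]
where the $V_\beta$ are uniquely determined vector-valued distributions in $t$. We then say that $V$ has \emph{transverse order} at most $m$, and we set
\[
\si_m(V):=\sum_{|\beta|=m}V_\beta\,\xi^\beta\,.
\]
The same definitions apply to a distribution supported at a point $x_0$, with $y=x-x_0$, $\xi\in\CC^3$ and no variable $t$.

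\begin{lemma}\label{L.symbol}
Let $J$ be nonradiating. Suppose that, in some open set, $J$ is supported on an arc or at a point and has transverse order at most $m$. Then, in that set,
\[
\xi\cdot\si_m(J)=0\qquad\text{whenever }\ \xi\cdot\xi=0\,.
\]
\end{lemma}

\begin{proof}
In the above coordinates, $\nabla$ is the sum of $e_1\pd_{y_1}+e_2\pd_{y_2}$ and a multiple of the derivative along a vector field tangent to the arc. Such a derivative does not raise the transverse order, and neither does multiplication by a smooth function. Hence, for $V$ of transverse order at most $j$,
\[
\si_{j+2}(\Delta V)=(\xi\cdot\xi)\,\si_j(V)\,,\qquad
\si_{j+2}(\curl^2V)=\xi\,\big(\xi\cdot\si_j(V)\big)-(\xi\cdot\xi)\,\si_j(V)\,.
\]
The same formulas hold in the case of a point.

In the open set under consideration, $W$ is supported on the same arc or point as $J$. Applying $\curl+\la$ to \eqref{nonrad}, we get
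\[
-(\Delta+\la^2)W=\curl^2J+\la\curl J\,.
\]
Multiplication by $\xi\cdot\xi$ is injective on polynomials, so $W$ has transverse order at most $m$. Comparing symbols,
\[
-(\xi\cdot\xi)\,\si_m(W)=\xi\,\big(\xi\cdot\si_m(J)\big)-(\xi\cdot\xi)\,\si_m(J)\,.
\]
It remains to take $\xi\neq 0$ with $\xi\cdot\xi=0$.
\end{proof}

In other words, $J$ annihilates the fields whose Taylor expansion in $y$ starts with $\chi(t)(\xi\cdot y)^m\xi$, where $\xi\cdot\xi=0$ and $\chi$ is a test function. In the case of a point, the powers $(\xi\cdot y)^{m+1}$ with $\xi\cdot\xi=0$ span the harmonic homogeneous polynomials of degree $m+1$. So in that case $J$ annihilates the gradient of every such polynomial.

\subsection{Negligible sets}\label{SS.negl}

Let $E$ be a separable Fr\'echet space. A map on an open subset of $E\times\RR^d$ is \emph{smooth} if all its iterated directional derivatives exist and are jointly continuous. The following is a variant of the shy sets of \cite{HSY}.

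\begin{definition}\label{D.negl}
A set $\cZ\subset E$ is \emph{negligible} if, for every dense linear subspace $H\subset E$, it can be covered by countably many closed sets $Z_j$ with the following property. There is a finite-dimensional subspace $F_j\subset H$ such that $Z_j\cap(p+F_j)$ has zero Lebesgue measure in $p+F_j$ for all $p\in E$.
\end{definition}

Translates and countable unions of negligible sets are negligible. If $H$ is a Fr\'echet space that is continuously and densely embedded in $E$, each $Z_j\cap H$ is closed and has empty interior in $H$. So $\cZ\cap H$ is meager in $H$. If $\mu$ is a Gaussian measure of full support, take as $H$ its Cameron--Martin space, which is dense \cite[Chapter 3]{Bogachev}. By Fubini's theorem, $\mu(Z_j-h)=0$ for some $h\in F_j$. As $\mu$ is quasi-invariant under translations by $H$, we get $\mu(Z_j)=0$. This proves the properties listed in the Introduction.

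\begin{lemma}\label{L.sard}
Let $\Phi$ be a smooth map from an open subset of $E\times\RR^d$ to $\RR^n$. Consider the set of $p\in E$ for which there is some $y$ such that $\Phi(p,y)=0$, the differential $D\Phi(p,y)$ is onto, and $D_y\Phi(p,y)$ is not onto. This set is negligible.
\end{lemma}

The condition on $D_y\Phi$ is automatic when $n>d$.

\begin{proof}
Fix $H$ and a point where $D\Phi$ is onto. By density, there is a finite-dimensional $F\subset H$ such that $D\Phi$ maps $F\times\RR^d$ onto $\RR^n$ at this point, and hence on an open neighborhood of it. Inside this neighborhood take a smaller one, $V\times B$, with $V$ closed and $B$ compact. The set of $p\in V$ such that $\Phi(p,\cdot)$ has a critical zero in $B$ is closed. By the parametric Sard theorem, it meets every translate of $F$ in a null set. Since $E\times\RR^d$ is second countable, countably many such neighborhoods suffice.
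\end{proof}

\section{The Poincar\'e map of a Beltrami field: jets and splittings}\label{S.jets}

In Subsection~\ref{SS.arc} we translate Lemma~\ref{L.symbol} into a statement about perturbations of the flow near an arc of an orbit. In Subsection~\ref{SS.subm} we use it to show that Poincar\'e maps and invariant manifolds can be moved freely.

The following terminology allows us to treat $\RR^3$ and bounded domains together. A \emph{family} is a smooth map $(p,x)\mapsto u_p(x)$, defined on an open subset of $E\times\RR^3$, such that each $u_p$ solves \eqref{Beltrami} in its domain $\Om_p$. Its \emph{variations} at $p$ are the fields $\frac d{d\ep}|_{\ep=0}\,u_{p+\ep h}$ with $h\in E$. We call $p$ \emph{flexible} if every distribution with thin support in $\Om_p$ that annihilates all the variations at $p$ is nonradiating. By Lemma~\ref{L.runge}, every parameter is flexible for the family $E=\cB$, $u_p=p$.

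\subsection{Perturbations near an arc}\label{SS.arc}

Let $u$ be a Beltrami field with flow $\phi_t$. At a point where $u\neq0$, take an orthonormal basis $e_1,e_2$ of $u^\perp$ and set
\[
\xi:=e_1+ie_2\,,\qquad S:=\xi\cdot(\xi\cdot\nabla)u\,.
\]
The function $S$ is the \emph{shear} of $u$, and its zero set does not depend on the basis. A nonconstant orbit is \emph{shear-free} if $S$ vanishes identically on it.

Let $\Sigma$ be a transverse section through a point $x_0$, with coordinates $y\in\RR^2$ centered at $x_0$. Let $\{\phi_t(x_0):t\in I\}$ be a short open arc of its orbit. Near this arc we use the flow box coordinates $(t,y)\mapsto\phi_t(y)$, in which $u=\pd_t$. Write $v^\perp(t,y)\in\RR^2$ for the $y$-component of a vector field $v$. If $v$ is supported in the flow box, the holonomy of $u+\ep v$ across the box is $\id+\ep Y_v+O(\ep^2)$, where
\begin{equation}\label{Yv}
Y_v(y):=\int_Iv^\perp(t,y)\,dt\,.
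\end{equation}
Let $L_t:\RR^2\to u(\phi_t(x_0))^\perp$ be the composition of $D\phi_t$ with the orthogonal projection. It is an isomorphism. With $\xi_t$ a smooth choice of $\xi$ along the arc, define the complex linear form
\[
z_t(y):=\xi_t\cdot L_ty\,.
\]
It does not vanish on nonzero real vectors, and its complex kernel is spanned by $L_t^{-1}\xi_t$.

\begin{lemma}\label{L.arc}
Let $\ell$ be a linear functional of the $m$-jet at $0$ of a planar vector field. Let $J$ be a nonradiating distribution such that $\langle J,v\rangle=\ell(Y_v)$ for all $v$ supported near the arc.
\begin{enumerate}
\item[(a)] For every $t\in I$, $\ell$ annihilates the Hamiltonian vector field of $z_t^{m+1}$.
\item[(b)] If $S\ne0$ on the arc, $\ell$ annihilates all the divergence-free homogeneous vector fields of degree $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Yv}, near the arc $J$ is supported on the arc and has transverse order at most $m$. Take $\chi\in C_c^\infty(I)$ and a complex field $v$ whose expansion in the normal variable $y'$ starts with $\chi(t)(\xi_t\cdot y')^m\xi_t$. By Lemma~\ref{L.symbol}, $\langle J,v\rangle=0$. On the other hand,
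\[
v^\perp(t,y)=\chi(t)\,z_t(y)^m\,L_t^{-1}\xi_t+O(|y|^{m+1})\,.
\]
As $\chi$ is arbitrary, $\ell$ annihilates $z_t^m\,L_t^{-1}\xi_t$ for each $t$. The vector $L_t^{-1}\xi_t$ spans the kernel of $z_t$, so this field is a nonzero multiple of the Hamiltonian field of $z_t^{m+1}$. This proves (a).

For $\eta_0\in\CC^2$, the vector $\eta:=L_t\eta_0$ satisfies $\dot\eta=(\eta\cdot\nabla)u$ modulo a multiple of $u$. Hence
\[
\tfrac d{dt}(\eta\cdot\eta)=2\,\eta\cdot(\eta\cdot\nabla)u\,.
\]
If the kernel of $z_t$ were spanned by a fixed vector $\eta_0$, then $\eta$ would be a nonzero multiple of $\xi_t$ for all $t$. This would give $\eta\cdot\eta\equiv0$, and so $S\equiv0$. Therefore, in case (b), the continuous curve $t\mapsto[z_t]\in\CC P^1$ is not constant and takes infinitely many values. The $(m+1)$-th powers of $m+2$ pairwise nonproportional linear forms span the homogeneous polynomials of degree $m+1$. Thus (b) follows from (a).
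\end{proof}

\subsection{Poincar\'e maps and splitting functions}\label{SS.subm}

We first define the objects to be perturbed. It is important that they make sense for every vector field $w$ close to $u$, whether or not it solves \eqref{Beltrami}. Their derivatives with respect to $w$ are then distributions.

Let $\ga$ be a periodic orbit. Take a small planar section $\Sigma$ that meets $\ga$ only once, with Euclidean coordinates $(s_1,s_2)$ and unit normal $N$. Let $f_w$ be the Poincar\'e map of $w$, written in the coordinates
\[
\Big(s_1,\ \int_0^{s_2}(w\cdot N)(s_1,s)\,ds\Big)\,.
\]
If $\Div w=0$, then $f_w$ preserves the standard area. We take its $k$-jet at the point that corresponds to $\ga$ when $w=u$, and we regard this point as the origin. The $k$-jets at the origin of area-preserving maps, with arbitrary target, form a manifold. We identify its tangent space at $f_u$ with the space of $k$-jets of divergence-free fields $Y$, by writing a variation of $f_u$ as $Df_u\,Y$. The derivative of the jet of $f_w$ at $w=u$ is a distribution supported in the union of $\ga$ and a segment of $\Sigma$. For $v$ supported near a short arc of $\ga$ disjoint from $\Sigma$, it is the jet of $Y_v$.

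Now let $c$ be an orbit that tends to $\si_-$ in the past and to $\si_+$ in the future. Here $\si_\pm$ are hyperbolic zeros or hyperbolic periodic orbits, possibly equal, and $c\neq\si_\pm$. The closure of $c$ is thin. Take a small section $\Sigma$ through $x_0\in c$. Flowing the local invariant manifolds of the continuations of $\si_\pm$ for a bounded time, we get pieces of $W^u(\si_-)\cap\Sigma$ and $W^s(\si_+)\cap\Sigma$ near $x_0$. Each is a point or a curve, and they have parametrizations $a_w(s)$ and $b_w(s')$ that depend smoothly on $w$. We will use two facts.
\begin{itemize}
\item If $w=u$ near $\overline c$, the germs of these pieces at $x_0$ are the same as for $u$.
\item Let $v$ be supported near a short arc of $c$ that precedes $x_0$. For $w=u+\ep v$, the germ of the stable piece does not move, and that of the unstable piece is moved by $\id+\ep Y_v+O(\ep^2)$.
\end{itemize}
If both pieces are curves and are tangent at $x_0$, we choose coordinates in which they are graphs $y_2=g_w^u(y_1)$ and $y_2=g_w^s(y_1)$, with zero slope at the origin when $w=u$. The \emph{splitting function} is $g^u_w-g^s_w$.

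\begin{proposition}\label{P.jets}
Let $p$ be a flexible parameter of a family, and let $k\geq0$. Take finitely many distinct orbits of $u_p$, each of which is either periodic and not shear-free, or an orbit of tangency between invariant manifolds of hyperbolic periodic orbits. Then the map that assigns to a parameter the $k$-jets of all the corresponding Poincar\'e maps and splitting functions is a submersion at $p$.
\end{proposition}

\begin{proof}
Otherwise, some nonzero covector annihilates the image of the differential. It has one component for each orbit. We extend the component of each periodic orbit to the jets of all planar vector fields, without raising the highest degree on which it is nonzero. Composing the covector with the derivative with respect to $w$, we obtain a distribution $J$ with thin support that annihilates all the variations at $p$. So $J$ is nonradiating.

Suppose that the component of some orbit of tangency is nonzero. Write it as $\sum_{j\leq m}c_j\,\pd_{y_1}^j|_{y_1=0}$ with $c_m\neq0$. Choose a short arc of this orbit that precedes its section and avoids the supports of the other components. Near this arc, $\langle J,v\rangle=\ell(Y_v)$, where
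\[
\ell(Y):=\sum_{j\leq m}c_j\,\frac{d^j}{dy_1^j}\Big|_{y_1=0}\big[Y_2-(g_u^u)'\,Y_1\big]\big(y_1,g_u^u(y_1)\big)\,.
\]
If $Y$ is homogeneous of degree $m$, then $\ell(Y)=c_m\,\pd_{y_1}^mY_2$. On the Hamiltonian field of $z_t^{m+1}$ this equals $\pm c_m(m+1)!\,z_t(1,0)^{m+1}$, which is not zero. This contradicts Lemma~\ref{L.arc}(a).

Hence only the components of periodic orbits can be nonzero. Let $\ell$ be a nonzero one, and let $m$ be the highest degree on which it does not vanish. Applying Lemma~\ref{L.arc}(b) on an arc of that orbit where $S\neq0$, we reach a contradiction.
\end{proof}

\begin{proposition}\label{P.conn}
The map $\Phi(p,s,s'):=a_{u_p}(s)-b_{u_p}(s')\in\RR^2$ is a submersion at each of its zeros for which $p$ is flexible.
\end{proposition}

\begin{proof}
Let $\ell$ be a covector on $\RR^2$ that annihilates the image of $D\Phi$ at such a zero, and let $c$ be the corresponding connecting orbit. Then $\ell$ annihilates the tangent spaces of both pieces. So the distribution
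\[
\langle J,v\rangle:=\tfrac d{d\ep}\big|_{\ep=0}\,\ell\big(a_{u_p+\ep v}(s)-b_{u_p+\ep v}(s')\big)
\]
does not depend on the parametrizations, and it is supported in $\overline c$. It annihilates the variations at $p$, so it is nonradiating. Near an arc of $c$ that precedes the section, it equals $\ell(Y_v(0))$. By Lemma~\ref{L.arc}(a) with $m=0$, $\ell$ annihilates $L_t^{-1}\xi_t$. The real and imaginary parts of this vector span $\RR^2$, so $\ell=0$.
\end{proof}

For the family $u_p=p\in\cB$, a differential that is onto a finite-dimensional space is still onto when restricted to the dense subspace $\cBd$. Thus Proposition~\ref{P.jets} proves Theorem~\ref{T.tang}(i).

\section{Proof of the main theorem}\label{S.proof}

Theorem~\ref{T.main} is the case $u_p=p\in\cB$ of the following result.

\begin{theorem}\label{T.family}
For every family there is a negligible set $\cZ\subset E$ with the following property. If $p\notin\cZ$ is flexible, then $u_p$ has no shear-free orbits and satisfies (i)--(iii) of Theorem~\ref{T.main} in $\Om_p$.
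\end{theorem}

We prove it in four steps. In the first three, ``almost all $p$'' means all flexible $p$ outside a negligible set.

\subsubsection*{Step 1: Zeros and shear-free orbits}

The map $(p,x)\mapsto u_p(x)$ is a submersion whenever $p$ is flexible. Indeed, if a distribution $c\,\de_x$ annihilates the variations at $p$, Lemma~\ref{L.symbol} shows that it annihilates all constant fields, so $c=0$. By Lemma~\ref{L.sard}, the zeros of $u_p$ are nondegenerate for almost all $p$. At a zero we have $\curl u_p=0$, so the Jacobian matrix is symmetric. Hence nondegenerate zeros are hyperbolic.

Next we work where $u_p(x)\neq0$. Choose $\xi$ as a smooth function of $u_p/|u_p|$ on each of finitely many charts of the sphere, and consider
\[
\Phi(p,x):=\big(S,\ u_p\cdot\nabla S\big)\in\CC^2\,.
\]
We claim that $\Phi$ is a submersion whenever $p$ is flexible. If not, there is $(c_0,c_1)\neq0$ such that the derivative of $\operatorname{Re}(c_0S+c_1\,u\cdot\nabla S)$ with respect to $u$ is a nonradiating distribution supported at $x$. Take Cartesian coordinates centered at $x$, with $u_p(x)$ pointing along the third axis and $\xi\cdot\nabla=\pd_1+i\pd_2$.

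If $c_1\ne0$, the distribution has order two, and its leading part is
\[
v\mapsto|u_p(x)|\operatorname{Re}\big(c_1\,\xi\cdot(\xi\cdot\nabla)\pd_3v\big)\,.
\]
On the gradient of the harmonic polynomial $\operatorname{Re}(\bar c_1x_3(x_1-ix_2)^2)$ it takes the value $4|u_p(x)||c_1|^2\neq0$. This contradicts Lemma~\ref{L.symbol}. If $c_1=0$, the polynomial $\operatorname{Re}(\bar c_0(x_1-ix_2)^2)$ gives a contradiction in the same way.

The equation $\Phi=0$ consists of four real conditions on $x\in\RR^3$. By Lemma~\ref{L.sard}, it has no solutions for almost all $p$. For these parameters there are no shear-free orbits.

\subsubsection*{Step 2: Periodic orbits}

By second countability, countably many local families of Poincar\'e maps $f_p:=f_{u_p}$ suffice to represent every periodic orbit of every $u_p$ as a fixed point.

Consider the $3$-jets of area-preserving germs that fix the origin. Those that are neither hyperbolic nor generic elliptic lie in a countable union of hypersurfaces. Indeed, each level set of the trace in $SL(2,\RR)$ is a finite union of submanifolds of positive codimension. Moreover, on elliptic jets without resonances up to order four, the twist is a smooth function with nonzero differential.

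Let $g$ be a local defining function of one of these hypersurfaces, and set
\[
\Phi(p,y):=\Big(f_p(y)-y,\ g\big(j^3[f_p(y+\cdot)-f_p(y)]\big)\Big)\in\RR^3\,,\qquad y\in\RR^2\,.
\]
By Proposition~\ref{P.jets}, $\Phi$ is a submersion at each zero for which $p$ is flexible and the orbit is not shear-free. By Lemma~\ref{L.sard} and Step 1, for almost all $p$ every periodic orbit is hyperbolic or generic elliptic.

\subsubsection*{Step 3: Transversality}

Countably many local continuations contain all the hyperbolic zeros and periodic orbits of all the fields $u_p$, together with their local invariant manifolds. Fix two such continuations $\si_\pm$ and an integer $T$. Consider the pairs $(p,x)$ such that $x\notin\si_\pm$, $\phi_{-T}(x)\in W^u_{\mathrm{loc}}(\si_-)$ and $\phi_T(x)\in W^s_{\mathrm{loc}}(\si_+)$. Near each such pair, the connecting orbits of this kind correspond to zeros of a map $\Phi$ as in Proposition~\ref{P.conn}. The intersection is transverse exactly when $D_{(s,s')}\Phi$ is onto.

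Again countably many maps $\Phi$ suffice. By Lemma~\ref{L.sard}, all the intersections are transverse for almost all $p$. This proves (i).

\subsubsection*{Step 4: Elliptic orbits and horseshoes}

No further parameters have to be discarded, since we will show that (i) implies (ii) and (iii). We start with a classical argument; compare \cite{Zehnder}.

\begin{lemma}\label{L.ell}
Let $f$ be a smooth area-preserving map whose periodic points are hyperbolic or generic elliptic. Every neighborhood of an elliptic fixed point contains a smooth invariant disk around it, infinitely many elliptic periodic points and infinitely many hyperbolic ones.
\end{lemma}

\begin{proof}
By the Birkhoff normal form, there are symplectic polar coordinates in which $f(I,\theta)=(I,\theta+\omega(I))$, with $\omega'(0)\neq0$, up to an error that is $O(I^4)$ together with its first derivatives. By Moser's twist theorem \cite{SM}, for small $\de$ there are smooth invariant circles with irrational rotation numbers in $\{\de<I<2\de\}$ and in $\{4\de<I<5\de\}$. Their rotation numbers differ by at least $c\de$, so some rational with denominator $q\leq C/\de$ lies strictly between them.

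By the Poincar\'e--Birkhoff theorem, $f^q$ has fixed points in the annulus bounded by these circles. They are nondegenerate, and their indices add up to zero. So at one of them the trace of $Df^q$ is greater than $2$, and at another it is less than $2$. The first point is hyperbolic.

At the second point, $Df^q$ is a product of $q$ matrices, each within $O(\de^4)$ of a lower triangular unipotent matrix with bounded entries. Any product of at most $q$ such unipotent matrices has norm $O(q)$. Expanding the product, we find that the trace of $Df^q$ is $2+O(q^3\de^4)=2+O(\de)$. So the second point is elliptic. Letting $\de\to0$ completes the proof.
\end{proof}

The suspension of an invariant disk is a regular vortex tube, so this proves (iii). For (ii) we use the following result of Oliveira and Contreras \cite{OC}; see \cite[Theorem 2.3(3)]{CO} for the statement. A \emph{connection} is a branch that belongs both to a stable and to an unstable manifold of periodic points.

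\begin{theorem}[\cite{OC}]\label{T.OC}
Let $f$ be an orientation-preserving homeomorphism of a compact connected orientable surface with boundary, of genus $0$ or $1$. Assume that $f$ preserves a finite measure that is positive on open sets. Let $x$ be an interior periodic saddle with no connections. Suppose that every periodic point in the closure of $W^u(x)\cup W^s(x)$ is a saddle, or is elliptic with multipliers that are not roots of unity. Then the four branches of $x$ have homoclinic points.
\end{theorem}

\begin{lemma}\label{L.disk}
Let $f$ be a smooth diffeomorphism of the closed disk that preserves an area form. Suppose that its periodic points are hyperbolic or generic elliptic, and that the invariant manifolds of the interior hyperbolic points meet transversally. Then $f$ has infinitely many hyperbolic periodic points, and all but finitely many of them have transverse homoclinic points on every branch. If there are no periodic points on the boundary, all of them do.
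\end{lemma}

\begin{proof}
A periodic point on the boundary has a real eigendirection, so it is hyperbolic. Such points have the same period, so there are finitely many of them. Each has exactly one branch in the interior. There are no connections between interior points, by transversality. Hence only finitely many interior hyperbolic points have a connection, and none does if the boundary has no periodic points. Theorem~\ref{T.OC} applies to all the others, and their homoclinic points are transverse by hypothesis.

If $f$ has an elliptic point, Lemma~\ref{L.ell} provides infinitely many hyperbolic ones. Suppose that it has no elliptic points and only finitely many hyperbolic ones. Then some iterate of $f$ fixes all its periodic points and has positive multipliers at them. The double of this iterate is an orientation-preserving homeomorphism of the sphere, all of whose fixed points have index $-1$. This contradicts the Lefschetz formula.
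\end{proof}

Now consider a regular vortex tube contained in $\Om_p$, and let $f$ be the return map to its section. It preserves the area form given by the flux of $u_p$. If $f$ had periodic points on the boundary circle, they would be hyperbolic. The arc between two consecutive ones would then be a connection, which contradicts (i). So (ii) follows from Lemma~\ref{L.disk} and the Birkhoff--Smale theorem. This completes the proof of Theorem~\ref{T.family}.\qed

\section{Homoclinic tangencies near elliptic orbits}\label{S.tang}

Our goal in this section is to prove Theorem~\ref{T.tang}(ii). We show that tangencies are forced whenever an elliptic point crosses a nondegenerate weak resonance. This involves only a finite jet of the Poincar\'e map, so Proposition~\ref{P.jets} applies. Tangencies of maps close to the identity were studied by quantitative methods in \cite{Duarte}.

Let $f_t$ be a smooth family of area-preserving maps that fix the origin, with multipliers $e^{\pm2\pi i(l/q+t)}$, where $l$ and $q$ are coprime and $q\geq5$. We recall the resonant normal form \cite{AKN}. In suitable symplectic polar coordinates, and up to terms of arbitrarily high order, $f_t$ is the composition of the rotation by $2\pi l/q$ with the time-one map of a Hamiltonian that is invariant under this rotation:
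\begin{equation}\label{normal}
H_t=h_t(I)+c_t\,I^{q/2}\cos(q\theta+\vartheta_t)+O(I^{q/2+1})\,,\qquad h_t(I)=2\pi tI+\tfrac12b_tI^2+\cdots
\end{equation}
Here $b_0$ is the twist. The condition $c_0\neq0$ is open and dense among the $(q-1)$-jets with a given linear part.

\begin{proposition}\label{P.tang}
If $b_0c_0\neq0$, there are arbitrarily small $t$ for which $f_t$ has a hyperbolic periodic orbit with a homoclinic tangency. The invariant manifolds of this orbit lie in a ball around the origin whose radius tends to zero with $t$.
\end{proposition}

\begin{proof}
We consider values of $t$ whose sign is opposite to that of $b_0$, say $t>0$. We write $F_t:=f_t^q$.

\subsubsection*{Step 1: The resonant chain}
Rotating the coordinates, we may assume that $\vartheta_t=0$. Let $I_t$ be the small positive zero of $h_t'$, and set $\mu:=I_t^{q/4}$ and $I=I_t+\mu r$. Since $q>4$, we have $\mu/I_t\to0$ as $t\to 0$. Then \eqref{normal} gives
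\[
F_t=\id+q\mu\,\big(X+o(1)\big)\,,\qquad X:=b_0r\,\pd_\theta+qc_0\sin(q\theta)\,\pd_r\,,
\]
in the $C^2$ norm on bounded ranges of $r$. The field $X$ is a pendulum with $q$ saddles. So for small $t$ the map $F_t$ has saddles $x_j(t)$, indexed by $j$ modulo $q$, that depend smoothly on $t$ and form a single orbit of $f_t$. Compact pieces of their invariant manifolds converge in $C^1$ to the separatrices of $X$ (see, e.g., \cite{FS}).

Each separatrix of $X$ joins two neighboring saddles and is approximated by an unstable and a stable branch. These two branches must meet, by Poincar\'e's area argument. Indeed, suppose that two upper branches are disjoint, say with the unstable one above the stable one. Applying $f_t$, the same holds between any two neighboring saddles. Go from each saddle to the next along the unstable branch, a short vertical segment and the stable branch. This gives a Jordan curve around the origin whose image under $F_t$ encloses a different area, which is impossible. The lower branches are treated in the same way.

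The map $f_0$ has nonzero twist and no resonances up to order four. By Moser's theorem it has arbitrarily small invariant circles around the origin that persist for small $t$. So the invariant manifolds of the points $x_j(t)$ lie in a ball $B_t$, centered at the origin, whose radius tends to zero with $t$.

Fix a small $t_0$, and assume for contradiction that there are no homoclinic tangencies of this orbit for any $t\in(0,t_0]$. The intersections just found are then transverse. By the inclination lemma, each unstable branch of $x_0(t)$ meets each stable branch of $x_0(t)$, for every $t\in(0,t_0]$.

\subsubsection*{Step 2: Continuation of homoclinic points}
We claim that every homoclinic point of $x_0(t_0)$ continues to all $t\in(0,t_0]$. Parametrize the two branches on which it lies by injective immersions $\alpha_t$ and $\beta_t$ of $\RR$ that depend smoothly on $t$ and satisfy
\[
F_t(\alpha_t(a))=\alpha_t(a+1)\,,\qquad F_t(\beta_t(b))=\beta_t(b+1)\,.
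\]
By transversality, a solution $(a(t),b(t))$ of $\alpha_t(a)=\beta_t(b)$ continues uniquely for as long as it stays bounded.

Suppose that it is defined on $(t_*,t_0]$ with $t_*>0$. By Step 1 there is a solution $(a_*(t),b_*(t))$ defined near $t_*$. If $a-a_*$ or $b-b_*$ equals an integer $j$ at some $t$, injectivity gives $(a,b)=(a_*+j,b_*+j)$ at that $t$. By uniqueness, this identity then holds for all $t>t_*$ close to $t_*$. Otherwise, each of $a-a_*$ and $b-b_*$ stays in an interval of length one. In both cases $(a,b)$ remains bounded as $t\to t_*$, which proves the claim.

\subsubsection*{Step 3: Winding numbers}
The point $x_0(t_0)$ belongs to a horseshoe. All but finitely many periodic points of a horseshoe are accumulated by it along their four branches \cite{PT}. Choose such a point, with period $n>1$ under $F_{t_0}$. It lies inside arbitrarily small curvilinear rectangles whose sides are arcs of branches of $x_0(t_0)$. Let $C_{t_0}$ be the boundary of a sufficiently small one. Along $C_{t_0}$, the winding number of $F_{t_0}-\id$ is $0$, and that of $F_{t_0}^n-\id$ is $\pm1$.

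By Step 2 we can continue the four corners to all $t\in(0,t_0]$. Joining them along the branches, we get a continuous family of closed curves $C_t$. The branches contain no periodic points, so both winding numbers are independent of $t$.

Since $DF_0(0)$ is the identity, $\ep_t:=\sup_{B_t}\|DF_t-\id\|$ tends to zero with $t$. The orbit of any $x\in C_t$ stays in $B_t$, so the vectors $d_j:=F_t^{j+1}(x)-F_t^j(x)$ satisfy $|d_{j+1}-d_j|\leq\ep_t|d_j|$. Therefore, for small $t$,
\[
\big|F_t^n(x)-x-nd_0\big|\leq n\big((1+\ep_t)^n-1\big)|d_0|<n|d_0|\,.
\]
So the two winding numbers are equal, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.tang}(ii)]
All the perturbations below belong to $\cBd$ and are as small as we wish. By Theorem~\ref{T.family}, after a first perturbation the elliptic orbit has nonzero twist and is not shear-free. Both conditions are open.

By Proposition~\ref{P.jets} with $k=1$, we can make its multipliers primitive $q$-th roots of unity for some $q\geq5$. The same proposition with $k=q-1$ allows us to arrange that $c_0\neq0$. It also gives a smooth path of perturbations whose Poincar\'e maps fix the origin and have multipliers $e^{\pm2\pi i(l/q+t)}$. Proposition~\ref{P.tang} yields an orbit of homoclinic tangency in $U$.

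Finally, we apply Proposition~\ref{P.jets} to the $2$-jet of its splitting function. This makes the second derivative nonzero while the value and the first derivative remain zero.
\end{proof}

\section{Beltrami fields on toroidal domains}\label{S.domains}

In this section we prove Theorem~\ref{T.domain}. The parameter is now the boundary, as in the generic theory of elliptic boundary value problems \cite{Henry}. In Subsection~\ref{SS.shape} we describe the variations of $u_\Om$. In Subsection~\ref{SS.bdry} we study the flow on the boundary, and in Subsection~\ref{SS.flex} we use this to prove flexibility. For $\la=0$, the shape derivative of the boundary flow was studied by Roussel \cite{Roussel}, who showed that it vanishes for axisymmetric domains. This is why Lemma~\ref{L.bdry} needs two steps.

\subsection{Variations of the field}\label{SS.shape}

Fix $\Om_0\in\cD_\la$. The nearby domains are bounded by normal graphs over $\pd\Om_0$ of small functions $p\in E:=C^\infty(\pd\Om_0)$. We pull them back to $\Om_0$ by diffeomorphisms that depend smoothly on $p$. In terms of the closed flux $2$-form $\omega$ and the pulled back metric $g$, Equation \eqref{Beltrami} reads $d{*_g}\omega=\la\omega$.

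By Hodge theory \cite{Schwarz}, $d{*_g}$ is an isomorphism from the closed $2$-forms of class $W^{r+1,4}$ with zero restriction to the boundary and zero flux onto the closed $2$-forms of class $W^{r,4}$. Hence $d{*_g}-\la$ is Fredholm of index zero, and it is invertible when $\la$ is not an eigenvalue. It follows that $u_p:=u_{\Om_p}$ is a family, and that its pullback to $\overline{\Om_0}$ is smooth in $(p,x)$ up to the boundary.

Fix $p$, and write $\Om:=\Om_p$ and $u:=u_p$. Let $n$ be the outer unit normal and let $D$ be a meridian disk. The standard div-curl estimate and a compactness argument give
\begin{multline}\label{est}
\|z\|_{W^{r+1,4}(\Om)}\leq C\Big(\|\curl z-\la z\|_{W^{r,4}(\Om)}+\|\Div z\|_{W^{r,4}(\Om)}\\
+\|z\cdot n\|_{W^{r+1,4}(\pd\Om)}+\Big|\int_Dz\cdot d\mathbf S\Big|\Big)\,.
\end{multline}

A variation of $p$ deforms the domain with a velocity field $X$, whose normal component $f:=X\cdot n$ is an arbitrary smooth function on $\pd\Om$. The tangential component only reparametrizes the boundary and does not affect the surjectivity statements below. So we take $X=fn$ on $\pd\Om$. The corresponding variation $v$ solves \eqref{Beltrami} and is smooth in $\overline\Om$. The derivative of the pulled back flux form corresponds to the field $v+\curl(u\times X)$, so
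\begin{equation}\label{var}
v+\curl(u\times X)\quad\text{is tangent to $\pd\Om$ and has zero flux.}
\end{equation}
In particular, $v\cdot n=\Div_{\pd\Om}(fu)$, and $v$ has zero flux through $D$ if $f$ vanishes on $\pd D$.

\subsection{The flow on the boundary}\label{SS.bdry}

\begin{lemma}\label{L.bdry}
For all $p$ outside a negligible set, the periodic orbits of $u_p$ on $\pd\Om_p$ are hyperbolic.
\end{lemma}

\begin{proof}
On $\pd\Om$, set $e:=u/|u|$, $\nu:=n\times e$, $\II(a,b):=b\cdot(a\cdot\nabla)n$ and
\[
\Theta:=2\,\II(e,\nu)+\la\,.
\]
The derivative of the pulled back vector field is $\dot u:=v+(X\cdot\nabla)u-(u\cdot\nabla)X$. The $e$-component of \eqref{Beltrami} reads $n\cdot\pd_\nu u-\nu\cdot\pd_nu=\la|u|$. Since $u\cdot n=0$, we also have $n\cdot\pd_\nu u=-|u|\,\II(e,\nu)$. Therefore
\begin{equation}\label{udot}
\nu\cdot\dot u=\nu\cdot v-f\,|u|\,\Theta\qquad\text{on }\pd\Om\,.
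\end{equation}
Near a given point of $\pd\Om$ we use coordinates $(t,y)$, centered at that point, in which $u=\pd_t$. We choose the disk $D$ away from this point.

\subsubsection*{Step 1: Generically, $\Theta$ does not vanish identically on any orbit}
We show that
\[
(p,x)\mapsto\big(\Theta,\ u\cdot\nabla\Theta,\ (u\cdot\nabla)^2\Theta\big)\in\RR^3
\]
is a submersion. As $x$ ranges over a surface, the claim then follows from Lemma~\ref{L.sard}.

Suppose that the variation of $\sum_{i\leq j}c_i(u\cdot\nabla)^i\Theta$ at $x$ vanishes for all $f$, where $j\leq2$ and $c_j\neq0$. Take
\[
f_k:=t^{j+1}y\,\chi(kt,ky)\,,
\]
where $\chi$ is a cutoff function equal to $1$ near the origin. As $k\to\infty$, $f_k\to0$ in $C^{j+1}$ and in $W^{j+2,4}$. By \eqref{est} and the Sobolev embedding, the corresponding fields $v$ and $\dot u$ tend to zero in $C^j(\pd\Om)$. The variation of $\II$ is $-\Hess f$ plus a term of order zero in $f$. So the variation of $\Theta$ is $-2\Hess f_k(e,\nu)+o(1)$ in $C^j$.

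Write $\nu=\nu^t\pd_t+\nu^y\pd_y$, where $\nu^y\neq0$. The variation of $(u\cdot\nabla)^i\Theta$ at $x$ then tends to $0$ for $i<j$, and to $-2(j+1)!\,\nu^y/|u|\neq0$ for $i=j$. This is a contradiction.

\subsubsection*{Step 2: Moving a periodic orbit}
Let $\ga\subset\pd\Om$ be a periodic orbit on which $\Theta\not\equiv0$, and let $P$ be its return map on a transversal in $\pd\Om$. The variation of $P$ at the fixed point is the integral of $\nu\cdot\dot u$ over $\ga$ against a positive weight. We show that it is nonzero for some $f$.

Center the coordinates at a point of $\ga$ where $\Theta\neq0$. Take a bump function $a\geq0$, positive at this point, whose support is so small that $\Theta\neq0$ on it and that it meets $\ga$ only in $\{y=0\}$. Set $f_k:=a\cos ky$. The corresponding variations satisfy $v_k\cdot n=b\cos ky$, where $b:=\Div_{\pd\Om}(au)$.

Let $\rho:=|\nabla_{\pd\Om}y|$, and let $d$ be the distance to $\pd\Om$. Extend $b$, $\rho$ and $y$ as constants along the normals, and define
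\[
\psi_k:=\chi(d)\,\frac b{k\rho}\,e^{-k\rho d}\cos ky\,,
\]
where $\chi$ is a cutoff function equal to $1$ near $0$ and such that $\psi_k$ vanishes near $D$. Then $\pd_n\psi_k=b\cos ky$ on $\pd\Om$. Since $|\nabla y|^2=\rho^2+O(d)$, the leading terms of $\Delta\psi_k$ cancel, and
\[
|\nabla\psi_k|+|\Delta\psi_k|\leq Ce^{-ckd}\,.
\]
The right-hand side tends to zero in $L^4(\Om)$. Applying \eqref{est} with $r=0$ to $z=v_k-\nabla\psi_k$, we find that this field tends to zero uniformly.

On $\ga$ we have $\nu\cdot\nabla\psi_k=O(1/k)$, because $\sin ky=0$ on $\ga\cap\supp a$. By \eqref{udot}, $\nu\cdot\dot u$ converges uniformly on $\ga$ to $-a|u|\Theta$. So the variation of $P$ is nonzero for large $k$.

Now we apply Lemma~\ref{L.sard} to countably many maps of the form $(p,s)\mapsto P_p(s)-s$, and we use Step 1. Outside a negligible set, every periodic orbit on the boundary has multiplier $P'\neq1$. This multiplier is positive, and the normal multiplier is its inverse, so the orbit is hyperbolic.
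\end{proof}

\subsection{Flexibility}\label{SS.flex}

\begin{lemma}\label{L.flex}
If the periodic orbits of $u_p$ on $\pd\Om_p$ are hyperbolic (in particular, if there are none), then $p$ is flexible.
\end{lemma}

\begin{proof}
We identify vector fields with $1$-forms. Let $J$ have thin support in $\Om$ and annihilate all the variations at $p$.

We first solve the adjoint problem. The distribution $W_0$ in \eqref{W0} is a curl and is smooth near $\pd\Om$. As $\la$ is not an eigenvalue, there is a smooth solution $z$ of \eqref{Beltrami} in $\overline\Om$ with $z\cdot n=-W_0\cdot n$ and any prescribed flux. Then $W:=W_0+z$ satisfies
\[
(\curl-\la)W=\curl J\,,\qquad \Div W=0\,,\qquad W\cdot n=0\,.
\]
Write $W=\curl A$, with $A$ smooth off $\supp J$. The restriction of $A$ to $\pd\Om$ is a closed form. We choose the flux of $z$ so that its period along a meridian vanishes. It is then the restriction of a smooth closed form on $\overline\Om$. Subtracting this form from $A$, we may assume that $A$ restricts to zero on $\pd\Om$.

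The distribution $\zeta:=W-\la A-J$ is closed in $\Om$ and smooth near $\pd\Om$. Its restriction $\beta$ to $\pd\Om$ coincides with that of $W$. The form $\beta$ is closed, and its period along a meridian is zero because the meridian bounds in $\Om$.

Let $v$ be a variation, and write $v=\curl a$ with $a$ smooth. By the boundary condition on $A$,
\[
\langle W,v\rangle=\langle A,\curl v\rangle=\la\langle A,v\rangle\,.
\]
By \eqref{var}, the restriction of $a+u\times X$ to $\pd\Om$ is closed and has zero period along a meridian. So its wedge product with $\beta$ has zero integral. Hence
\[
\langle J,v\rangle=-\langle\zeta,\curl a\rangle=\int_{\pd\Om}\beta\wedge a=-\int_{\pd\Om}\beta\wedge(u\times X)=\int_{\pd\Om}f\;u\cdot W\,d\si\,.
\]
Since $f$ is arbitrary, $\beta(u)=0$.

Let $D$ be a global section, and let $P$ be the return map of $\pd D$. The restriction of $\beta$ to $\pd D$ is the differential of a function $\kappa$. As $\beta$ is closed and $\beta(u)=0$, the difference $\kappa\circ P-\kappa$ is constant. It is zero because $\kappa$ is bounded.

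If $P$ has no periodic points, all its orbits have the same $\omega$-limit set. Otherwise, every orbit converges to one of finitely many periodic orbits. In both cases the continuous invariant function $\kappa$ takes finitely many values, so it is constant. Thus $\beta$ vanishes at the points of $\pd D$, and hence everywhere, since it is invariant under the flow.

We have shown that $W=0$ on $\pd\Om$. So the extension of $W$ by zero satisfies the first two equations of \eqref{nonrad} in $\RR^3$. It is analytic on the connected set $\RR^3\backslash\supp J$ and vanishes outside $\Om$. Therefore $\supp W\subset\supp J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.domain}]
By Lemmas~\ref{L.bdry} and~\ref{L.flex} and Theorem~\ref{T.family}, for all $p$ outside a negligible set the field $u_p$ satisfies (i)--(iii) in $\Om_p$, and its periodic orbits on the boundary are hyperbolic. For these parameters, Lemma~\ref{L.disk} applies to the return map of a global section of $\overline{\Om_p}$. It yields infinitely many hyperbolic periodic orbits, all but finitely many of which have transverse homoclinic orbits.

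Negligible sets are meager, and countably many charts cover $\cD_\la$. So these properties hold on a residual set of domains. Finally, a transverse homoclinic orbit in $\Om$ persists under small deformations of the domain. Hence the domains whose field has a horseshoe contain an open and dense subset of $\cD_\la$.
\end{proof}

\end{document}
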